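\documentclass{amsart}

\usepackage{amssymb,amsmath,amscd}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\ghto}{\overset{GH}\longrightarrow}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
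\newcommand{\hX}{\widehat{X}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\intr}{\mathcal{R}^\circ_{\epsilon,\delta}}

\title[Fundamental groups away from codimension four]{Ricci curvature and fundamental groups \\ away from codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_i^n\ghto X$ be closed manifolds with
$$\Ric\ge-(n-1),\quad \mathrm{diam}(M_i)\le D,\quad \mathrm{vol}(M_i)\ge v>0.$$
Pan showed that $\pi_1(M_i)$ is a quotient of the fundamental group of an effective regular set of $X$. We replace this set by the complement of a canonical closed set $\Sigma$ of codimension at least four. We prove that $\pi_1(X-\Sigma)$ is finitely presented, that its local groups are finite, and that it surjects onto $\pi_1(M_i)$ with kernel normally generated by elements of the local groups. Conversely, every finitely presented group and every finite family of kernels normally generated by finitely many torsion elements occur. This classifies, for each $n\ge4$, the pairs of fundamental groups carried by two noncollapsing sequences with a common limit.
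\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider a convergent sequence $M_i\ghto X$ of closed $n$-manifolds with
\begin{equation}\label{eq:cond}
\Ric\ge-(n-1),\quad \mathrm{diam}(M_i)\le D,\quad \mathrm{vol}(M_i)\ge v>0.
\end{equation}
We ask how much $X$ knows about $\pi_1(M_i)$. For $n\le3$ the spaces $M_i$ and $X$ are eventually homeomorphic (see \cite{BPS} and its references), so we assume $n\ge4$ throughout. Then non-contractible loops may shrink to points \cite{Ot}. Two homomorphisms compare $M_i$ with $X$, and both are defined by drawing nearby loops. Below, $\intr$ is the interior of the set of points whose $r$-balls are $\epsilon r$-close to Euclidean balls for all $r\le\delta$.

\begin{thm}\cite{PW,Pan}\label{thm:known}
Let $x_i\in M_i$ converge to a regular point $x\in X$. For small $\epsilon>0$, sufficiently small $\delta>0$ and all large $i$, there are surjective homomorphisms
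$$\pi_1(\intr,x)\overset{\psi_i^\delta}\longrightarrow\pi_1(M_i,x_i)\overset{\phi_i}\longrightarrow\pi_1(X,x)$$
whose composition is induced by the inclusion.
\end{thm}

The forward map $\phi_i$ is due to Pan--Wei and the backward map $\psi^\delta_i$ to Pan. The domain of $\psi_i^\delta$ depends on two parameters, and it is often much too large. For instance, if $X$ is the product of a convex surface and a sphere, then the sharp vertices of the surface contribute a free group to $\pi_1(\intr)$, although $M_i$ is simply connected. Also, Theorem \ref{thm:known} does not describe the kernel of $\psi_i^\delta$.

Our main result uses a single group attached to $X$ and describes the kernel. We write $\Theta(z)=\lim_{r\to0}\Hm^n(B_r(z))/\mathrm{vol}(B^n_r(0))$ for the volume density. For the set $\Sigma$ below, the \emph{local group} $\Pi_z$ of $z\in X$ is the image of $\pi_1(B_r(z)-\Sigma)$ in $\pi_1(X-\Sigma)$ for small $r$. We shall see that it is well defined up to conjugacy.

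\begin{mainthm}\label{thm:A}
Let $(M_i,x_i)\ghto(X,x)$ satisfy (\ref{eq:cond}), where $x$ is regular. There is a closed set $\Sigma$ of singular points, depending only on $X$, with
$$\Hm^n(B_r(\Sigma))\le C(n,D,v)\,r^4\quad\text{for }0<r\le1,$$
such that the following hold for all large $i$.\\
(1) Drawing nearby loops defines a surjective homomorphism
$$\psi_i:\pi_1(X-\Sigma,x)\to\pi_1(M_i,x_i).$$
(2) The composition $\phi_i\circ\psi_i$ is the map $\iota_\star$ induced by $\iota:X-\Sigma\hookrightarrow X$.\\
(3) Every local group is finite, with $|\Pi_z|\le1/\Theta(z)$.\\
(4) $\ker\psi_i$ is the normal closure of the groups $\Pi_z\cap\ker\psi_i$, and $\ker\iota_\star$ is the normal closure of the groups $\Pi_z$. Each of the two kernels is the normal closure of at most $C(n,D,v)$ elements of finite order.
\end{mainthm}

Theorem \ref{thm:A} contains Theorem \ref{thm:known}; see Remark \ref{rem:recover}. The next result identifies $\Sigma$, and extends Anderson's finiteness theorem \cite{An} to the groups $\pi_1(X-\Sigma)$. We call a closed set $S\subseteq X$ \emph{thin} if there are $C>0$ and $k>3$ with $\Hm^n(B_r(S))\le Cr^k$ for $0<r\le1$. A thin set $S$ is \emph{saturated} if $\pi_1(X-S')\to\pi_1(X-S)$ is an isomorphism for every thin $S'\supseteq S$.

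\begin{mainthm}\label{thm:B}
Let $X$ be a limit of closed $n$-manifolds with (\ref{eq:cond}).\\
(1) $\Sigma$ is the smallest saturated thin set, and $\Sigma=\{z\,|\,\Pi_z\neq\{e\}\}$. At a point of $\Sigma$, we have $\Theta\le1/2$ and no tangent cone splits off $\R^{n-3}$.\\
(2) The metric completion $\hX$ of the universal cover of $X-\Sigma$, with the measure $\Hm^n$, is an $\RCD(-(n-1),n)$ space.\\
(3) $\pi_1(X-\Sigma)$ is finitely presented. For given $n,D,v$, these groups fall into finitely many isomorphism classes.
\end{mainthm}

In particular, $\pi_1(M_i)\simeq\pi_1(X)$ for large $i$ whenever $\Sigma$ is empty. There are no further restrictions on the groups and kernels, even under two-sided Ricci bounds.

\begin{mainthm}\label{thm:C}
Let $n\ge4$ and let $\Pi$ be a finitely presented group. Let each of $N_1,\dots,N_m$ be the normal closure of finitely many elements of finite order in $\Pi$. Then there are $D,v>0$, a compact Riemannian $n$-orbifold $X$ with $\pi_1(X-\Sigma)\simeq\Pi$, and for each $j$ a sequence $M_{i,j}\ghto X$ with (\ref{eq:cond}) and $|\Ric|\le n-1$, such that $\ker\psi_i=N_j$ along the $j$-th sequence. If some $N_j$ is nontrivial, then $\Sigma$ has dimension exactly $n-4$.
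\end{mainthm}

Pan \cite{Pan} asked whether sufficiently close manifolds with (\ref{eq:cond}) have isomorphic fundamental groups. Brena \cite{Bre} answered this negatively, with the pair $(\{e\},\Z_2)$ and $\Ric\ge0$. Bellati--Bustamante \cite{BB} gave Ricci-flat examples for $(\{e\},\Z_2)$ and $(\Z_2,\Z_2^2)$, and for their products with free abelian groups. Theorems \ref{thm:A} and \ref{thm:C} determine all possible pairs under (\ref{eq:cond}).

\begin{maincor}\label{cor:D}
Let $n\ge4$. For finitely presented groups $G_1,G_2$, the following are equivalent.\\
(1) For some $D,v>0$, there are sequences of closed $n$-manifolds $M_{i,1}$ and $M_{i,2}$ with (\ref{eq:cond}), $\pi_1(M_{i,j})\simeq G_j$ and $d_{GH}(M_{i,1},M_{i,2})\to0$.\\
(2) There are finite sets $T_j\subseteq G_j$ of elements of finite order such that
$$G_1/\langle\!\langle T_1\rangle\!\rangle\simeq G_2/\langle\!\langle T_2\rangle\!\rangle.$$
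\end{maincor}

Thus any two finite groups occur as a pair, and so do $\{e\}$ and $\mathrm{PSL}_2(\Z)$. Two non-isomorphic torsion-free groups never do.

\begin{rems}
We comment on related work and on the limits of our results.\\
(1) Theorem \ref{thm:B}(2) is a removable singularity theorem. For spaces that are smooth off a small set, such theorems are due to Honda--Sun \cite{HS} and Antonelli--Sz\'ekelyhidi \cite{AS}, and our cutoff argument follows this line of work. Fu--Guo--Song--Wang \cite{FGSW} proved that the completed universal cover of the regular locus of a klt Calabi--Yau variety is RCD. They use Braun's finiteness theorem for local fundamental groups \cite{Bra} as an input. Here $X-\Sigma$ is not smooth, and local finiteness is a conclusion. The ramified orientation cover of a Ricci limit space was studied by Brena--Bru\`e--Pigati \cite{BBP}.\\
(2) Codimension four comes from Proposition \ref{prop:gap}. Its closest predecessor is a theorem of Huang--Huang \cite[Theorem 3.1]{HH}: an open manifold with $\Ric\ge0$, Euclidean volume growth and an asymptotic cone splitting off $\R^{n-3}$ is simply connected. See also \cite{BPS,CRX,KL}. We need a version for nonsmooth spaces and non-free actions, which we prove by a degree argument.\\
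(3) The implication (1)$\Rightarrow$(2) in Corollary \ref{cor:D} can also be derived from \cite{PR,Wa}. The new direction is the converse.\\
(4) Theorem \ref{thm:C} allows $X$ to vary. For a given $X$, Theorem \ref{thm:A} leaves finitely many candidates for $\ker\psi_i$, and we do not decide which of them occur. We also make no claim that our examples have $\Ric\ge0$.
\end{rems}

The proofs have three ingredients. Heat flow estimates show that covers branched along thin sets keep the Ricci lower bound. The degree argument, together with the estimates of Cheeger--Jiang--Naber \cite{CJN}, confines all branching to codimension four. The examples come from trees of Gibbons--Hawking orbifolds glued with varying orientations.

\tableofcontents

\section{Preliminaries}\label{sec:pre}

\subsection{Regularity theory of noncollapsed spaces}

Put $K=-(n-1)$. A \emph{noncollapsed space} is an $\RCD(K,n)$ space whose measure is $\Hm^n$. Limits under (\ref{eq:cond}) are examples, and so are their universal covers \cite{MW}. A pointed sequence is \emph{noncollapsing} if the unit balls at the base points have volume bounded below. Let $V(r)$ be the volume of an $r$-ball in hyperbolic $n$-space.

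\begin{thm}\label{pre:reg}
(1) \cite{CC1,DG} Noncollapsed spaces satisfy volume comparison, including $\Hm^n(B_r(z))\le V(r)$. Their tangent cones are metric cones, and almost every point is regular. The limit of a noncollapsing sequence is a noncollapsed space, and volumes of balls converge.\\
(2) \cite{CC2,KM} If $A$ is a closed subset of a noncollapsed space $Y$ with $\Hm^{n-1}(A)=0$, then $Y-A$ is path connected and its intrinsic metric is the restriction of $d$.\\
(3) \cite{CC1,KM} Let $Y_j\ghto Y$ be noncollapsing and let $w\in Y$ be regular. There are embeddings $h_j$ of the closed unit ball $\overline{B^n}$ into $Y_j$ that converge uniformly to an embedding $h$ into a prescribed neighborhood of $w$. Moreover, $w\in h(B^n)$, and the sets $h_j(B^n)$ are open and contain balls of a fixed radius about points $w_j\to w$.
\end{thm}

Item (3) is the Reifenberg theorem, with the Arzel\`a--Ascoli theorem applied to its uniformly bi-H\"older charts.

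A noncollapsed space has no boundary if and only if its singular set is $\Hm^{n-1}$-null \cite{BNS}. We call it \emph{orientable} if it has no boundary and its open set of manifold points is orientable.

\begin{thm}\cite{BNS,BBP}\label{pre:orient}
A noncollapsed space without boundary is orientable if some open subset with $\Hm^{n-1}$-null complement is an orientable manifold. The limit of a noncollapsing sequence of orientable spaces is orientable.
\end{thm}

A ball $B_r(z)$ is \emph{$(l,\epsilon)$-symmetric} if its pointed Gromov--Hausdorff distance to the $r$-ball about a vertex of some cone $\R^l\times C(Z)$ is less than $\epsilon r$. Let $\mathcal{S}^{n-4}_\epsilon$ be the closed set of points $z$ such that no ball $B_r(z)$ with $0<r<1$ is $(n-3,\epsilon)$-symmetric.

\begin{thm}\label{pre:limit}
Let $X$ be a limit under (\ref{eq:cond}).\\
(1) \cite{CC1} $X$ has no boundary.\\
(2) \cite{CJN} $\Hm^n(B_r(\mathcal{S}^{n-4}_\epsilon))\le C(n,D,v,\epsilon)r^4$ for $0<r\le1$.\\
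(3) \cite{PW} For $z\in X$ and $R>0$, there is $r>0$ such that loops in $B_r(z)$ are contractible in $B_R(z)$. This also holds for pointed noncollapsed Ricci limit spaces.
\end{thm}

By (3), every connected open subset of $X$ has a simply connected universal cover.

\subsection{Heat flow}

A \emph{test function} is a bounded Lipschitz function $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$.

\begin{thm}\label{pre:heat}
Let $X$ be a compact noncollapsed space with heat flow $H_t$.\\
(1) \cite{JLZ,Sa} $H_t$ is bounded from $L^1$ to $L^\infty$, and $|\nabla H_tF|\le e^{-Kt}H_t|\nabla F|$.\\
(2) \cite{MN} For $z\in X$ and $r\le1$, there is a test function $0\le\eta\le1$, equal to $1$ on $B_r(z)$ and supported in $B_{2r}(z)$, with $r|\nabla\eta|+r^2|\Delta\eta|\le C(n)$.\\
(3) \cite{Ji,Gi2} A function with bounded Laplacian on an open set is locally Lipschitz there. If $F\in D(\Delta)$ is Lipschitz and $\eta$ is a test function, then $\langle\nabla\eta,\nabla F\rangle\in W^{1,2}$.
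\end{thm}

We also use the local Sobolev-to-Lipschitz property: if $|\nabla f|\le L$ almost everywhere on an open set, then $f$ is locally $L$-Lipschitz there.

\begin{thm}\label{pre:BE}
Consider a complete separable metric measure space with full support and at most exponential volume growth. Suppose that $W^{1,2}$ is a Hilbert space and that the Sobolev-to-Lipschitz property holds. Let $P_t$ be the heat flow.\\
(1) \cite{AGS,Sa} If $|\nabla P_tf|^2\le e^{-2Kt}P_t|\nabla f|^2$ for all $f\in W^{1,2}$, then the space is $\RCD(K,\infty)$, and $|\nabla f|^2\in W^{1,2}$ for all test functions $f$.\\
(2) \cite{EKS,AMS} The space is $\RCD(K,n)$ if and only if
\begin{equation}\label{eq:bochner}
\frac12\int|\nabla f|^2\Delta\varphi\ge\int\varphi\Big(\frac{(\Delta f)^2}{n}+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2\Big)
\end{equation}
for all $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$ and all $0\le\varphi\in D(\Delta)$ with $\varphi,\Delta\varphi\in L^\infty$.
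\end{thm}

\subsection{Equivariant GH convergence}

For an isometric action of $\Gamma$ on $(Y,y)$, let $\pi$ be the quotient map and let $\Gamma(R)=\{\gamma\,|\,d(\gamma y,y)<R\}$. The action is \emph{proper} if every $\Gamma(R)$ is finite. It is \emph{admissible} if it is proper, both $Y$ and $Y/\Gamma$ are noncollapsed spaces, and the points with nontrivial stabilizer form an $\Hm^{n-3}$-null set. The next two lemmas are Anderson's counting argument \cite{An}; compare \cite[Section 5]{Pan}.

\begin{lem}\label{lem:count}
For an admissible action and $r,s>0$, we have
$$|\Gamma(s)|\cdot\Hm^n(B_r(\pi y))\le V(r+s).$$
In particular, the stabilizer of $y$ has order at most $1/\Theta(\pi y)$.
\end{lem}

\begin{proof}
The map $\pi$ is a local isometry where the action is free. Almost every point of $B_r(\pi y)$ has a lift in $B_r(y)$ with trivial stabilizer, and hence at least $|\Gamma(s)|$ lifts in $B_{r+s}(y)$. This gives the inequality. Now let $s\to0$ and then $r\to0$.
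\end{proof}

\begin{lem}\label{lem:discrete}
Let $(Y_j,y_j,\Gamma_j)\ghto(Y,y,\Gamma)$ be admissible actions whose quotients form a noncollapsing sequence. Then $\Gamma$ acts properly. If $\gamma_j\in\Gamma_j$ converges to $e$, then $\gamma_j=e$ for all large $j$.
\end{lem}

\begin{proof}
Take $z\in Y$ with $\pi z$ regular, and $z_j\to z$. There are $r,s>0$ with $2\Hm^n(B_r(\pi z))>V(r+s)$. By volume convergence and Lemma \ref{lem:count}, for large $j$ every nontrivial element of $\Gamma_j$ moves $z_j$ by at least $s$. The same then holds for $\Gamma$ and $z$. Both claims follow, because bounded sets in $Y$ are precompact.
\end{proof}

\begin{lem}\cite[Theorem I.8.10]{BH}\label{lem:present}
Let $\Gamma$ act isometrically on a length space $(Y,y)$ with quotient of diameter at most $D$, and let $R>2D$. Then $\Gamma(R)$ generates $\Gamma$. If $Y$ is simply connected, then the relations $ab=c$ that hold among elements of $\Gamma(R)$ give a presentation of $\Gamma$.
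\end{lem}

Every subsequence of a sequence with (\ref{eq:cond}) has a further subsequence along which the universal covers converge equivariantly \cite{FY}:
\begin{equation}\label{CD:cover}
\begin{CD}
(\tM_i,\tilde x_i,\Gamma_i) @>GH>> (Y,y,\Gamma)\\
@VV\pi_iV @VV\pi V\\
(M_i,x_i) @>GH>> (X,x)=(Y/\Gamma,\pi y).
\end{CD}
\end{equation}
Here $\Gamma_i=\pi_1(M_i,x_i)$. The group $\Gamma$ acts properly by Lemma \ref{lem:discrete}, and $Y$ is orientable by Theorem \ref{pre:orient}.

\section{Examples: two fillings of a flat cone}\label{sec:exmp}

In this section we construct the local models for Theorem \ref{thm:C}. Let $W_k=\C^2/\Z_{k^2}$, where a generator acts by $(\omega,\omega^{k-1})$ with $\omega=e^{2\pi\sqrt{-1}/k^2}$. We desingularize $W_k$ in two ways with arbitrarily small Ricci curvature.

\begin{defn}
Let $\Lambda\le O(4)$ act freely on $S^3$, and let $\Lambda'$ be a normal subgroup. The cone $\R^4/\Lambda$ has \emph{$\Lambda/\Lambda'$-fillings} if for every $\eta>0$ there is a complete orientable $4$-manifold $N$ with the following properties:\\
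(1) $|\Ric|\le\eta$;\\
(2) outside a compact set of diameter at most $10$, $N$ is isometric to $\{r>1\}\subseteq\R^4/\Lambda$;\\
(3) $\Lambda=\pi_1(S^3/\Lambda)\to\pi_1(N)$ is surjective with kernel $\Lambda'$.
\end{defn}

Since $\eta$ is arbitrary, a filling can be inserted at any scale with arbitrarily small Ricci curvature.

\begin{lem}\label{lem:glue}
Let $O$ be an orientable Ricci-flat ALE $4$-orbifold with finitely many singular points, asymptotic to $\R^4/\Lambda$. Suppose that $\Lambda$ surjects onto the fundamental group of the underlying space with kernel $\Lambda'$, and that the tangent cones at the singular points have simply connected fillings. Then $\R^4/\Lambda$ has $\Lambda/\Lambda'$-fillings.
\end{lem}

\begin{proof}
Let $g_0$ denote the flat metric. On the end, $|\nabla^l(g-g_0)|=O(r^{-\tau-l})$ for some $\tau>0$. Interpolate between $g$ and $g_0$ on $\{R/2\le r\le R\}$ and scale distances by $1/R$. For large $R$ this gives (2), with $|\Ric|=O(R^{-\tau})$. Fix such an $R$.

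In normal coordinates at a singular point, write $g=g_0+h$ with $|\nabla^lh|=O(r^{2-l})$ for $l\le2$. Let $\mathcal{L}$ be the linearization of $\Ric$ at $g_0$. Since $\Ric(g)=0$, we have $\mathcal{L}h=O(r^2)$. Given $\rho>0$, take a logarithmic cutoff $\chi(r)$ that vanishes near $0$, equals $1$ for $r\ge\rho$, and satisfies $r|\chi'|+r^2|\chi''|\le\rho$. On $\{r\le\rho\}$,
$$\Ric(g_0+\chi h)=\chi\mathcal{L}h+O(\rho)+O(r^2)=O(\rho).$$
The new metric is flat near the singular point, and we insert a small simply connected filling there. By van Kampen's theorem, replacing a cone by a simply connected piece does not change the fundamental group.
\end{proof}

\begin{exmp}\label{exmp:ball}
Let $k\ge2$. The Gibbons--Hawking manifold \cite{GH} with centers at the vertices of a regular $k$-gon is the simply connected surface $\{z_1z_2=z_3^k-1\}$. The group $\Z_k$ acts on it freely and isometrically by $(\omega^kz_1,\omega^{-k}z_2,\omega^kz_3)$, and the quotient is asymptotic to $W_k$; see \cite{Su,Wr}. The cover has a connected end, so $\Z_{k^2}$ surjects onto the fundamental group $\Z_k$ of the quotient. By Lemma \ref{lem:glue}, $W_k$ has $\Z_k$-fillings.
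\end{exmp}

\begin{prop}\label{prop:fill}
For every $k\ge1$, the cone $W_k$ has simply connected fillings.
\end{prop}

For $k=2$, this is the orientation reversal used in \cite{Bre,BB}. Zhou \cite{Zh} resolved all such singularities with $\Ric\ge0$, at the price of shrinking the link. We keep the cone flat.

\begin{proof}
For independent primitive vectors $u,w\in\Z^2$, let $C(u,w)$ be the quotient of $\C^2$ by $\Z^2/(\Z u+\Z w)$, where $su+tw$ acts by $(e^{2\pi\sqrt{-1}s},e^{2\pi\sqrt{-1}t})$. This action is free on $S^3$. The isometry class of $C(u,w)$ is unchanged if we apply an element of $\mathrm{GL}_2(\Z)$, exchange $u$ and $w$, or change the sign of one of them. For $h\ge1$ and integers $a<b$ prime to $h$, put
$$C_h(a,b)=C((a,h),(b,h)).$$
Then $C_h(a,b)\simeq C_h(a+h,b+h)$, and $W_k\simeq C_k(-1,k-1)$. Call a cone \emph{good} if it has simply connected fillings. The cone $C_1(a,b)$ is the $A_{b-a-1}$ singularity. It is good because it is the asymptotic cone of a simply connected Gibbons--Hawking manifold.

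\emph{Claim. If $a<c<b$ are prime to $h$, and $C_h(a,c)$ and $C_h(c,b)$ are good, then $C_h(a,b)$ is good.}

Take the Gibbons--Hawking orbifold with two centers of multiplicities $c-a$ and $b-c$. It has an isometric $2$-torus action that fixes the centers. The isotropy circles over the three segments of the axis are generated by $(a,1),(c,1),(b,1)$ in a suitable basis of the lattice. Identify this lattice with $\Z\times h\Z$, so that the generators become $(a,h),(c,h),(b,h)$. Now divide by the subgroup $\Z^2/(\Z\times h\Z)$ of the torus. The three vectors are primitive in $\Z^2$, so this subgroup acts freely away from the centers. The quotient is a Ricci-flat ALE orbifold asymptotic to $C_h(a,b)$, with tangent cones $C_h(a,c)$ and $C_h(c,b)$ at the centers. It retracts onto the $2$-sphere over the middle segment, so it is simply connected. The claim follows from Lemma \ref{lem:glue}.

Changing one sign gives two isometries:
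$$C_k(-1,1)\simeq C_1(-k,k)\quad(k\ge1),\qquad C_k(1,k-1)\simeq C_{k-2}(-1,k-1)\quad(k\ge3).$$
For the first, exchange the coordinates of $-(-1,k)$ and $(1,k)$. For the second, apply $(s,t)\mapsto(t-s,t-2s)$ to $(1,k)$ and $-(k-1,k)$. By the first isometry, every $C_k(-1,1)$ is good.

We now use induction on $k$. The cones $W_1=\R^4$ and $W_2\simeq C_2(-1,1)$ are good. Let $k\ge3$. The cones $C_{k-2}(-1,k-3)\simeq W_{k-2}$ and $C_{k-2}(k-3,k-1)\simeq C_{k-2}(-1,1)$ are good. By the claim, so is $C_{k-2}(-1,k-1)\simeq C_k(1,k-1)$. Applying the claim to $C_k(-1,1)$ and $C_k(1,k-1)$ shows that $W_k$ is good.
\end{proof}

\section{Covers branched along thin sets}\label{sec:cover}

The goal of this section is the following theorem. The cover may have infinitely many sheets, so we do not know in advance that its completion is locally compact, or even that its balls have finite volume.

\begin{thm}\label{thm:cover}
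Let $X$ be a compact noncollapsed space and let $S\subseteq X$ be thin. Let $\pi:\hU\to U=X-S$ be a connected normal covering with deck group $G$. Then the completion $\hX$ of $\hU$ in the lifted length metric is a noncollapsed space. The group $G$ acts on it admissibly, with quotient $X$.
\end{thm}

Fix $k>3$ with $\Hm^n(B_r(S))\le Cr^k$. By volume comparison, $S$ can be covered by $Cr^{k-n}$ balls of radius $r$. Thus $\Hm^{n-3}(S)=0$, and the intrinsic metric of $U$ is $d$. The map $\pi$ extends to $\hX$, and $\hX-\hU=\pi^{-1}(S)$. We write $\m$ both for $\Hm^n$ on $X$ and for its lift to $\hU$. Put $T_r=\hU\cap\pi^{-1}(B_r(S))$.

Sufficiently small balls in $\hU$ are isometric to balls in $X$, so the local Sobolev calculus of $X$ transfers to $\hU$. Let $\mathcal{W}$ be the closure of $\Lip_c(\hU)$ in the $W^{1,2}$-norm. Let $\Delta$ and $P_t$ be the generator and the sub-Markovian semigroup of the Dirichlet form $\int|\nabla f|^2$ on $\mathcal{W}$. The set $\mathcal{D}=\bigcup_{t>0}P_t(L^2)$ is preserved by $\Delta$.

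We need two families of cutoff functions. For small $r$, take a maximal $r$-separated set $\{z_a\}$ in $S$. Take $\eta_a$ as in Theorem \ref{pre:heat}(2), equal to $1$ on $B_{2r}(z_a)$. By bounded overlap, $\chi_r=\prod_a(1-\eta_a)$ satisfies
\begin{equation}\label{eq:cutoff}
\chi_r=0\text{ on }B_r(S),\quad\chi_r=1\text{ off }B_{4r}(S),\quad r|\nabla\chi_r|+r^2|\Delta\chi_r|\le C.
\end{equation}
Next, cover the support of $\chi_r$ by finitely many small balls with cutoffs $\eta'_b$ supported in evenly covered balls. Lifting the functions $\chi_r\eta_b'\prod_{b'<b}(1-\eta'_{b'})$ to all sheets gives
\begin{equation}\label{eq:partition}
\chi_r\circ\pi=\sum_\beta\zeta_\beta,\qquad\zeta_\beta\ge0,\qquad\sum_\beta\big(|\nabla\zeta_\beta|+|\Delta\zeta_\beta|\big)\in L^\infty(\hU).
\end{equation}
Each $\zeta_\beta$ is supported in a small ball. From now on we write $\chi_r$ for $\chi_r\circ\pi$.

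\begin{lem}\label{lem:dominate}
(1) For $t>0$, $g\in L^2(\hU)$ and a Borel set $E\subseteq U$,
$$\int_{\pi^{-1}(E)}(P_tg)^2\le C_t\,\|g\|_2^2\;\m(E).$$
(2) $P_t1=1$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:dominate}
P_t(h\circ\pi)\le(H_th)\circ\pi\quad\text{for }0\le h\in L^\infty(X).
\end{equation}
Let $g\in L^2(\hU)$ with $0\le g\le h\circ\pi$, and let $\lambda>0$. Let $w\ge0$ be the lift of $(\lambda-\Delta_X)^{-1}h$. For a precompact open set $\Omega\subseteq\hU$, let $u_\Omega\in W^{1,2}_0(\Omega)$ solve $(\lambda-\Delta)u_\Omega=g$. Testing both equations with $(u_\Omega-w)_+\in W_0^{1,2}(\Omega)$ gives $u_\Omega\le w$. As $\Omega$ exhausts $\hU$, we obtain $(\lambda-\Delta)^{-1}g\le w$. Iterating this and using $P_t=\lim_l(1-t\Delta/l)^{-l}$, we find $P_tg\le(H_th)\circ\pi$. Letting $g$ increase to $h\circ\pi$ proves (\ref{eq:dominate}).

(1) By Jensen's inequality, symmetry and (\ref{eq:dominate}),
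$$\int_{\pi^{-1}(E)}(P_tg)^2\le\int g^2\,P_t1_{\pi^{-1}(E)}\le\|g\|_2^2\,\|H_t1_E\|_\infty\le C_t\|g\|_2^2\,\m(E).$$

(2) Let $g\ge0$ be bounded with compact support. Its sums over the fibers of $\pi$ are bounded by a constant $C_g$. By (\ref{eq:dominate}), for all $s>0$,
$$\int_{T_{4r}}P_sg\le C_g\int_XH_s1_{B_{4r}(S)}\le Cr^k.$$
Test the heat equation with $\zeta_\beta$ and sum over $\beta$. This is allowed because $\|P_sg\|_1\le\|g\|_1$. We get
$$\Big|\int\chi_r(P_tg-g)\Big|=\Big|\int_0^t\!\!\int P_sg\,\Delta\chi_r\,ds\Big|\le Ctr^{k-2}.$$
Letting $r\to0$ gives $\int P_tg=\int g$, which proves (2).
\end{proof}

\begin{lem}\label{lem:decay}
Let $f\in\mathcal{D}$. Then $f$ is bounded, and on each small ball it agrees with a test function of $X$. Moreover, with $C$ depending on $f$,
$$\int_{T_r}f^2\le Cr^k,\qquad\int_{T_r}|\nabla f|^2\le Cr^{k-2}.$$
\end{lem}

\begin{proof}
Lemma \ref{lem:dominate}(1) gives the first estimate. As $E$ is arbitrary, it also shows that $f$ is bounded. The same holds for $\Delta f\in\mathcal{D}$, so $f$ is locally Lipschitz by Theorem \ref{pre:heat}(3). For a test cutoff $\eta$ with small support, the same theorem gives
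$$\Delta(\eta f)=\eta\Delta f+2\langle\nabla\eta,\nabla f\rangle+f\Delta\eta\in W^{1,2}.$$
Thus $\eta f$ is a test function.

Let $0\le\xi\le1$ be a $(1/r)$-Lipschitz function that equals $1$ on $T_r$ and vanishes off $T_{2r}$. Then $\xi^2f\in\mathcal{W}$, and integration by parts gives
$$\int\xi^2|\nabla f|^2\le4\int f^2|\nabla\xi|^2+2\int\xi^2|f\Delta f|\le Cr^{k-2}.\qedhere$$
\end{proof}

\begin{lem}\label{lem:gradient}
We have $|\nabla P_tg|\le e^{-Kt}P_t|\nabla g|$ for $g\in\mathcal{W}$. Moreover, $|\nabla P_tg|\le L_t\|g\|_\infty$ for $g\in L^2\cap L^\infty$, where $L_t$ depends only on $n$ and $t$.
\end{lem}

\begin{proof}
Write $\nu_f=\nabla f/|\nabla f|$, with $\nu_f=0$ where $\nabla f=0$. By convexity,
\begin{equation}\label{eq:convex}
|\nabla f'|\ge|\nabla f|+\langle\nu_f,\nabla(f'-f)\rangle.
\end{equation}
Let $F$ be a test function on $X$, and let $0\le\zeta\in D(\Delta_X)$. Integrate the gradient estimate in Theorem \ref{pre:heat}(1) against $\zeta$, apply (\ref{eq:convex}) to $F$ and $H_tF$, and differentiate at $t=0$. This gives
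$$\int\zeta\langle\nu_F,\nabla\Delta F\rangle\le\int(\Delta\zeta-K\zeta)|\nabla F|.$$

Now let $f,\varphi\in\mathcal{D}$ with $\varphi\ge0$. By Lemma \ref{lem:decay}, this inequality applies to $f$ with $\zeta=\zeta_\beta\varphi$. The sum over $\beta$ converges absolutely by (\ref{eq:partition}), and we obtain
$$\int\chi_r\varphi\langle\nu_f,\nabla\Delta f\rangle\le\int\chi_r(\Delta\varphi-K\varphi)|\nabla f|+\int\big(2\langle\nabla\chi_r,\nabla\varphi\rangle+\varphi\Delta\chi_r\big)|\nabla f|.$$
By (\ref{eq:cutoff}), Lemma \ref{lem:decay} and the Cauchy--Schwarz inequality, the last integral is at most
$$C\big(r^{-1}r^{k-2}+r^{-2}r^{k/2}r^{(k-2)/2}\big)=2Cr^{k-3}.$$
Since $k>3$, letting $r\to0$ yields
\begin{equation}\label{eq:L1}
\int\varphi\langle\nu_f,\nabla\Delta f\rangle\le\int(\Delta\varphi-K\varphi)|\nabla f|.
\end{equation}

For $g\in\mathcal{W}$ and $0\le u\in L^2$, put $\Phi(s)=\int P_{t-s}u\,|\nabla P_sg|$. This function is continuous on $[0,t]$ and locally Lipschitz on $(0,t)$. Let $f=P_sg$ and $\varphi=P_{t-s}u$. By (\ref{eq:convex}) and (\ref{eq:L1}),
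$$\limsup_{\tau\downarrow0}\frac{\Phi(s)-\Phi(s-\tau)}{\tau}\le\int\varphi\langle\nu_f,\nabla\Delta f\rangle-\int\Delta\varphi\,|\nabla f|\le-K\Phi(s).$$
Hence $\Phi(t)\le e^{-Kt}\Phi(0)$, which is the first claim.

For the second claim, let $0\le u\in L^1\cap L^\infty$. The first claim and Jensen's inequality give
$$\frac{d}{ds}\int P_su\,(P_{t-s}g)^2=2\int P_su\,|\nabla P_{t-s}g|^2\ge2e^{2Ks}\int u\,|\nabla P_tg|^2.$$
Integrating in $s$, we find $2\big(\int_0^te^{2Ks}ds\big)|\nabla P_tg|^2\le\|g\|_\infty^2$.
\end{proof}

\begin{lem}\label{lem:proper}
Closed balls in $\hX$ are compact, and their measure grows at most exponentially.
\end{lem}

\begin{proof}
Let $A_j$ be a compact exhaustion of $\hU$. By Lemma \ref{lem:gradient} and the local Sobolev-to-Lipschitz property, the functions $P_11_{A_j}$ are $L_1$-Lipschitz on the length space $\hU$. By Lemma \ref{lem:dominate}(2) they increase to $1$ almost everywhere, and hence everywhere. Given $z\in\hU$, choose $j$ with $P_11_{A_j}(z)\ge3/4$. Then $P_11_{A_j}\ge1/2$ on $B_{r_0}(z)$, where $r_0=1/(4L_1)$. Therefore
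$$\m(B_{r_0}(z))\le2\m(A_j)<\infty.$$

Since $X$ is compact, finitely many $G$-orbits form an $(r_0/2)$-dense subset of $\hU$. So the balls of radius $r_0/2$ have uniformly bounded measure. By path lifting, $\m(B_s(z))\ge\m(B_s(\pi z))\ge c(s)>0$. Thus the balls of radius $r_0/4$ are uniformly totally bounded. In particular, each is covered by at most $N$ balls of radius $r_0/8$, for some fixed $N$. As $\hX$ is a complete length space, it follows by induction that a ball of radius $jr_0/8$ is covered by at most $N^j$ balls of radius $r_0/8$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
A $G$-orbit in $\hU$ is uniformly discrete, so $G$ acts properly by Lemma \ref{lem:proper}. Completing $\hU/G=U$ gives $\hX/G=X$. For each bounded set $B\subseteq\hX$, the fibers of $\pi$ meet $B$ in a bounded number of points. Hence $\m(B\cap T_r)\le Cr^k$, and $B\cap\pi^{-1}(S)$ is covered by $Cr^{k-n}$ balls of radius $r$. So $\pi^{-1}(S)$ is $\Hm^{n-3}$-null, and $\m=\Hm^n$ on $\hX$.

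Minimal weak upper gradients are local and $\hU$ has full measure. Therefore $W^{1,2}(\hX)$ is a Hilbert space containing $\mathcal{W}$, and it has the Sobolev-to-Lipschitz property. Lipschitz functions $f$ with bounded support are dense in it. For such $f$, the functions $\chi_rf\in\Lip_c(\hU)$ converge to $f$ in $W^{1,2}$, because $\int f^2|\nabla\chi_r|^2\le Cr^{k-2}$. Thus $W^{1,2}(\hX)=\mathcal{W}$, and $P_t$ is the heat flow of $\hX$. By Lemma \ref{lem:gradient}, Jensen's inequality and Theorem \ref{pre:BE}(1), $\hX$ is $\RCD(K,\infty)$.

Every $f\in\mathcal{D}$ is a test function on $\hX$ by Lemmas \ref{lem:decay} and \ref{lem:gradient}. So $|\nabla f|^2\in\mathcal{W}$. Write the left side of (\ref{eq:bochner}) as $-\frac12\int\langle\nabla|\nabla f|^2,\nabla\varphi\rangle$. In this form the inequality holds for $0\le\varphi\in\Lip_c(\hU)$, by the Bochner inequality of $X$, Lemma \ref{lem:decay} and a partition of unity. By density and truncation, it holds for all bounded $0\le\varphi\in\mathcal{W}$. Finally, for $f\in D(\Delta)$ with $\Delta f\in\mathcal{W}$, apply (\ref{eq:bochner}) to $P_tf$ and let $t\to0$. By Theorem \ref{pre:BE}(2), $\hX$ is $\RCD(K,n)$.
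\end{proof}

\section{Fixed points of limit actions}\label{sec:fix}

We now show that an admissible action has no small displacements over an almost $(n-3)$-symmetric ball.

\begin{prop}\label{prop:gap}
Given $n$ and $v>0$, there is $\epsilon=\epsilon(n,v)>0$ with the following property. Let $\Gamma$ act admissibly on an orientable space $(Y,y)$ with $\Hm^n(B_1(\pi y))\ge v$. If $B_r(\pi y)$ is $(n-3,\epsilon)$-symmetric for some $r\le1$, then $d(\gamma y,y)\ge\epsilon r$ for all $\gamma\neq e$.
\end{prop}

The obstruction is topological, and we prove it first.

\begin{lem}\label{lem:degree}
Let $(Y_j,y_j)\ghto(Y,y)$ be a noncollapsing sequence of orientable spaces. Let $g_j$ be isometries of a fixed prime order $p$ with $\Hm^{n-3}(\Fix(g_j))=0$, converging to an isometry $g$ that fixes $y$. Then there is no homeomorphism $F:Y\to\R^n$ with
$$|F|=d(y,\cdot),\qquad F\circ g=T\circ F,$$
where $T\in O(n)$ fixes $\R^{n-3}\times\{0\}$ pointwise.
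\end{lem}

\begin{proof}
Suppose that $F$ exists. Then $T^p=1$. Let $A_j$ be the set of manifold points of $Y_j$. It is a connected, $g_j$-invariant, orientable manifold with $\Hm^{n-1}$-null complement. Let $\Omega_j=\bigcup_lg_j^l\,\overline{B}_3(y_j)$. By Lipschitz approximation and extension, there are Lipschitz maps $F_j:\Omega_j\to\R^n$ converging uniformly to $F$. Replacing $F_j$ by $\frac1p\sum_lT^{-l}F_jg_j^l$, we may assume $F_j\circ g_j=T\circ F_j$. Let $Q$ be the open unit ball of $\R^n$. For large $j$, we have $F_j^{-1}(\overline Q)\subseteq B_2(y_j)$.

\emph{Step 1. After an arbitrarily small equivariant Lipschitz perturbation of $F_j$, some $T$-fixed point $q\in Q$ has a finite preimage contained in $A_j-\Fix(g_j)$.}

The projection of $F_j(\Omega_j\cap\Fix(g_j))$ to $\R^{n-3}$ has measure zero. So there is $q\in Q\cap(\R^{n-3}\times\{0\})$ such that the compact set $F_j^{-1}(q)$ misses $\Fix(g_j)$. As $p$ is prime, $\langle g_j\rangle$ acts freely on this set. Cover it by finitely many sets $O_a=\{u_a>1/2\}$, where $u_a$ is Lipschitz and the $p$ translates of its support are disjoint. For a tuple $\xi=(\xi_a)$ of vectors in $\R^n$, the map
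$$F^\xi=F_j+\sum_a\sum_{l=0}^{p-1}(u_a\circ g_j^{-l})\,T^l\xi_a$$
is equivariant. For small $\xi$, the preimage of $q$ lies in $\bigcup_aO_a$.

On $\overline{O_a}$, the equation $F^\xi(z)=q$ has the form $\Xi(z)=\xi_a$, where $\Xi$ is a Lipschitz map that depends only on the other components of $\xi$. We have $\Hm^n(\overline{O_a})<\infty$ and $\Hm^n(\overline{O_a}-A_j)=0$. By Eilenberg's coarea inequality, for almost every $\xi_a$ the set $\Xi^{-1}(\xi_a)$ is finite and lies in $A_j$. By Fubini's theorem, almost every small $\xi$ has the required property. We keep the name $F_j$ for the perturbed maps, chosen so that they still converge to $F$.

\emph{Step 2. The degree of $F_j$ is divisible by $p$.}

The compact set $F_j(\Omega_j-A_j)$ is $\Hm^{n-1}$-null. Its complement $Q_j$ in $Q$ is therefore open, dense and connected, and it contains $q$. The map $F_j:F_j^{-1}(Q_j)\to Q_j$ is a proper map of oriented $n$-manifolds. Its degree $d_j$ is the sum of the local degrees at the points of $F_j^{-1}(q)$. These points form free $\langle g_j\rangle$-orbits. If $p$ is odd, then $g_j$ and $T$ preserve orientation, so the local degree is constant on each orbit. If $p=2$, it is constant up to sign. In both cases $p$ divides $d_j$.

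\emph{Step 3. The degree is $\pm1$ for large $j$.}

Choose a regular point $w\in B_1(y)$, and take $h_j$ and $h$ as in Theorem \ref{pre:reg}(3). Choose $q_j\in Q_j$ converging to $F(w)$. Since $F$ is injective, the sets $F_j^{-1}(q_j)$ converge to $w$, and so they eventually lie in $h_j(B^n)$. The maps $F_j\circ h_j$ converge uniformly to the embedding $F\circ h$. Hence, for large $j$,
$$d_j=\pm\deg(F_j\circ h_j,B^n,q_j)=\pm\deg(F\circ h,B^n,F(w))=\pm1.$$
This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Suppose that there are counterexamples $(Y_j,y_j,\Gamma_j)$ with $\epsilon_j\to0$, radii $r_j$ and elements $\gamma_j\ne e$. Scale distances by $(\sqrt{\epsilon_j}\,r_j)^{-1}$. The quotients remain noncollapsing by volume comparison. After passing to a subsequence,
$$(Y_j,y_j,\Gamma_j)\ghto(Y,y,\Gamma),\qquad Y/\Gamma=\R^{n-3}\times C(Z),\qquad d(\gamma_jy_j,y_j)\to0,$$
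and $\pi y$ is a vertex of the cone. The orbit $\Gamma y$ is discrete by Lemma \ref{lem:discrete}. We pass to an equivariant tangent cone at $y$ and take a diagonal sequence. This preserves the three properties above, and allows us to assume that $Y$ is a cone with vertex $y$ and that $\Gamma$ fixes $y$.

By Lemma \ref{lem:discrete}, $\Gamma$ is finite, and it is nontrivial because it contains a limit of the $\gamma_j$. Take $g\in\Gamma$ of prime order $p$, and $g_j\in\Gamma_j$ converging to $g$. By the same lemma, $g_j$ has order $p$ for large $j$.

By the splitting theorem \cite{Gi1}, $Y=\R^l\times Y'$, where $Y'$ contains no line. The group $\Gamma$ preserves this splitting. Given a line through $\pi y$, lift its two halves to rays from $y$. Any two such lifts form a line, because $\pi$ is $1$-Lipschitz. So the lifts lie in $\R^l$, and they are fixed by $\Gamma$. The $\Gamma$-fixed subspace of $\R^l$ therefore has dimension at least $n-3$. Hence $Y=\R^{n-3}\times C(W)$, and $\Gamma$ acts only on $W$.

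The space $(W,\Hm^2)$ is $\RCD(1,2)$ by \cite{Ke}, so it is an Alexandrov surface of curvature at least $1$ by \cite{LS}. By Theorem \ref{pre:orient}, $Y$ is orientable. Thus $W$ has no boundary and is not a projective plane, which means that it is a $2$-sphere. Every periodic homeomorphism of the $2$-sphere is conjugate to an orthogonal map \cite{CK}. Taking the cone of the conjugacy for $g$, and then the product with $\R^{n-3}$, gives a homeomorphism excluded by Lemma \ref{lem:degree}.
\end{proof}

\section{Construction of $\Sigma$ and $\psi_i$}\label{sec:construction}

In this section and the next, $(M_i,x_i)\ghto(X,x)$ is as in Theorem \ref{thm:A}. Unit balls in $M_i$ and $X$ have volume at least some $v_1(n,D,v)>0$. Let $\epsilon=\epsilon(n,v_1)$ be given by Proposition \ref{prop:gap}, and put $S_0=\mathcal{S}^{n-4}_\epsilon$. This set is thin by Theorem \ref{pre:limit}(2).

For a thin set $S$, let $G_S=\pi_1(X-S)$, and let $\hX_S$ be the completed universal cover of $X-S$. By Theorem \ref{thm:cover}, $G_S$ acts admissibly on $\hX_S$.

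\begin{lem}\label{lem:quotient}
Let a group $G$ act properly on a noncollapsed space $Y$ with $Y/G=X$, and freely over the complement of a thin set $S$. Then the monodromy $\mu:G_S\to G$ is surjective, and $Y=\hX_S/\ker\mu$.
\end{lem}

\begin{proof}
By properness, $\pi^{-1}(S)$ is $\Hm^{n-3}$-null. By Theorem \ref{pre:reg}(2), its complement is a connected normal cover of $X-S$, and $Y$ is the completion of this cover in its length metric.
\end{proof}

\begin{lem}\label{lem:free}
In the convergence (\ref{CD:cover}), $\Gamma$ acts freely over $X-S_0$. For every thin $S\supseteq S_0$, the group $G_S$ acts freely on $\hX_S$ over $X-S_0$.
\end{lem}

\begin{proof}
Let $z\in Y$ with $\pi z\notin S_0$, and let $z_i\in\tM_i$ converge to $z$. Some ball $B_r(\pi z)$ with $r<1$ is $(n-3,\epsilon)$-symmetric, and so is $B_r(\pi_iz_i)$ for large $i$. Since $\tM_i$ is orientable, Proposition \ref{prop:gap} shows that nontrivial elements of $\Gamma_i$ move $z_i$ by at least $\epsilon r$. This passes to the limit and proves the first claim.

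By Lemma \ref{lem:quotient}, there is a map $\hX_S\to Y$ that is a locally isometric covering over $Y-\pi^{-1}(S)$. Pulling back the manifold part of the orientable space $Y$ shows that $\hX_S$ is orientable, by Theorem \ref{pre:orient}. So Proposition \ref{prop:gap} applies to $\hX_S$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} and of Theorem \ref{thm:A}(3)]
Let $S\supseteq S_0$ be thin. Let $\Sigma_S\subseteq X$ be the image of the points of $\hX_S$ with nontrivial stabilizer. It is closed, and $\Sigma_S\subseteq S_0$ by Lemma \ref{lem:free}.

Let $S'$ be closed with $\Sigma_S\subseteq S'\subseteq S$. The inclusion induces a map $G_S\to G_{S'}$, which is surjective by Lemma \ref{lem:quotient} applied to $\hX_{S'}$. The monodromy of $\hX_S$ over $X-S'$ is a left inverse of this map. Therefore
\begin{equation}\label{eq:purity}
G_S\simeq G_{S'},\qquad\hX_S=\hX_{S'}.
\end{equation}
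Taking $S'=S_0$, we see that $\hX_S$ and $\Sigma_S$ do not depend on $S\supseteq S_0$. We call them $\hX$ and $\Sigma$, and put $\Pi=\pi_1(X-\Sigma,x)$. Taking $S'=\Sigma$ proves Theorem \ref{thm:B}(2). The volume estimate for $\Sigma$, and the claim on tangent cones, follow from $\Sigma\subseteq S_0$.

If $S'\supseteq\Sigma$ is thin, apply (\ref{eq:purity}) with $S=S'\cup S_0$, first to $S'$ and then to $\Sigma$. This shows that $\Sigma$ is saturated. Conversely, let $S'$ be saturated and $S=S'\cup S_0$. Then $\hX_{S'}=\hX_S=\hX$ by Lemma \ref{lem:quotient}. So the action on $\hX$ is free over $X-S'$, and $\Sigma\subseteq S'$. Thus $\Sigma$ is the smallest saturated thin set. In particular, it depends only on $X$.

Let $\hat z\in\hX$ lie over $z$. For small $r$, the ball $B_r(\hat z)$ meets only its translates by the stabilizer of $\hat z$. The set $B_r(\hat z)-\pi^{-1}(\Sigma)$ is connected by Theorem \ref{pre:reg}(2), so it is a component of the preimage of $B_r(z)-\Sigma$. Hence the stabilizer of $\hat z$ is the local group $\Pi_z$, up to conjugacy. Lemma \ref{lem:count} gives $|\Pi_z|\le1/\Theta(z)$. This proves Theorem \ref{thm:A}(3) and completes Theorem \ref{thm:B}(1).

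Finally, fix a lift $\hat x$ of $x$ as base point. Lemma \ref{lem:count} with $r=2D$ gives
\begin{equation}\label{eq:bound}
|\Pi(3D)|\le V(5D)/v.
\end{equation}
Apply Lemma \ref{lem:present} to the universal cover of $X-\Sigma$. It presents $\Pi$ by the generators $\Pi(3D)$ and relations of the form $ab=c$. By (\ref{eq:bound}), there are only finitely many such presentations. This proves Theorem \ref{thm:B}(3).
\end{proof}

To return to $M_i$, we need a global comparison of $\tM_i$ with $Y$. The isomorphisms in the next lemma are due to Pan--Rong \cite{PR}. We include the proof because we also need the maps $f_i$. We fix metrics on $M_i\sqcup X$ that realize the convergence.

\begin{lem}\label{lem:global}
In the convergence (\ref{CD:cover}), for large $i$ there are isomorphisms $\theta_i:\Gamma\to\Gamma_i$, maps $f_i:\tM_i\to Y$ and numbers $\eta_i\to0$ such that:\\
(1) $f_i(\tilde x_i)=y$, and $f_i\circ\theta_i(\gamma)=\gamma\circ f_i$ for all $\gamma\in\Gamma$;\\
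(2) $f_i(z_i)\to z$ whenever $z_i\to z$;\\
(3) $d(\pi f_i(z),\pi_iz)\le\eta_i$ for all $z$, and $d(f_iz,f_iz')\le d(z,z')+\eta_i$ if $d(z,z')\le1$.
\end{lem}

\begin{proof}
Choose $R>2D$ different from every $d(\gamma y,y)$. For each $\gamma\in\Gamma(R)$, choose $\gamma_i\in\Gamma_i$ converging to $\gamma$. By Lemma \ref{lem:discrete}, for large $i$ the map $\gamma\mapsto\gamma_i$ is a bijection $\Gamma(R)\to\Gamma_i(R)$, and $ab=c$ holds if and only if $a_ib_i=c_i$. Let $G$ be the group with generators $\Gamma(R)$ and these relations. Lemma \ref{lem:present} gives isomorphisms $\theta_i:G\to\Gamma_i$ and a surjection $G\to\Gamma$. For $w\in G$, the elements $\theta_i(w)$ converge to the image of $w$. If this image is trivial, then $\theta_i(w)=e$ for large $i$, and so $w=e$. Thus $G=\Gamma$. By Lemma \ref{lem:discrete} again, any sequence converging to $\gamma\in\Gamma$ is eventually $\theta_i(\gamma)$.

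Choose a set $E_i\subseteq\overline{B}_D(\tilde x_i)$ of orbit representatives that contains $\tilde x_i$. Define $f_i$ on $E_i$ by a pointed approximation realizing the convergence, and extend it by (1). For (2), write $z_i=\beta_ie_i$ with $\beta_i\in\Gamma_i$ and $e_i\in E_i$. Along a subsequence, $e_i\to e_\infty$ and $\beta_i\to\gamma$. Then $\beta_i=\theta_i(\gamma)$ for large $i$, and $f_i(z_i)=\gamma f_i(e_i)\to\gamma e_\infty=z$. By (1), it suffices to check (3) for $z\in E_i$, where it follows from (2).
\end{proof}

Two loops are \emph{$\delta$-close} if they are at distance at most $\delta$ at every parameter value. The following statement is the precise form of Theorem \ref{thm:A}(1).

\begin{thm}\label{thm:psi}
For all large $i$ there are surjective homomorphisms $\psi_i:\Pi\to\pi_1(M_i,x_i)$ with the following property. For every compact $A\subseteq X-\Sigma$ there is $\delta>0$ such that, for all large $i$,
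\begin{equation}\label{eq:nearby}
\psi_i[\sigma]=[\sigma_i]
\end{equation}
whenever $\sigma$ is a loop in $A$ at $x$ and $\sigma_i$ is a $\delta$-close loop in $M_i$ at $x_i$.
\end{thm}

\begin{proof}
Assume first that (\ref{CD:cover}) holds. By Lemmas \ref{lem:quotient} and \ref{lem:free}, there is a surjection $\mu:\Pi\to\Gamma$ with $Y=\hX/\ker\mu$. Stabilizers in $\Gamma$ are images of stabilizers in $\Pi$, so $\Gamma$ acts freely over $X-\Sigma$. Put $\psi_i=\theta_i\circ\mu$.

Choose $\delta>0$ so that nontrivial elements of $\Gamma$ move every point of $\pi^{-1}(A)$ by at least $10\delta$. Let $i$ be so large that $\eta_i\le\delta$. Lift $\sigma$ and $\sigma_i$ to paths $\tilde\sigma$ and $\tilde\sigma_i$ starting at $y$ and $\tilde x_i$, and put
$$a(t)=d(f_i\tilde\sigma_i(t),\tilde\sigma(t)).$$
By Lemma \ref{lem:global}(3), the point $f_i\tilde\sigma_i(t)$ is within $2\delta$ of the orbit of $\tilde\sigma(t)$. So either $a(t)\le2\delta$ or $a(t)\ge8\delta$. By the same lemma, the jumps of $a$ are at most $\delta$. Since $a(0)=0$, we conclude that $a(1)\le2\delta$. The endpoints are $f_i\tilde\sigma_i(1)=\theta_i^{-1}([\sigma_i])y$ and $\tilde\sigma(1)=\mu([\sigma])y$. Hence $\theta_i^{-1}[\sigma_i]=\mu[\sigma]$, which is (\ref{eq:nearby}).

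For the whole sequence, fix finitely many loops $\sigma^a$ that generate $\Pi$, and loops $\sigma_i^a$ at $x_i$ converging uniformly to them. Along any subsequence with (\ref{CD:cover}), the assignment $[\sigma^a]\mapsto[\sigma_i^a]$ eventually extends to the surjection $\theta_i\circ\mu$. Every subsequence contains one of this kind. So the assignment extends to a surjection $\psi_i$ for all large $i$. If (\ref{eq:nearby}) failed for some $A$, it would fail along a subsequence with $\delta\to0$. Passing to a further subsequence with (\ref{CD:cover}) would contradict the previous paragraph.
\end{proof}

\begin{rem}\label{rem:recover}
For small $\epsilon$, the closure of $\intr$ is a compact subset of $\{\Theta>1/2\}\subseteq X-\Sigma$. By (\ref{eq:nearby}), Pan's map $\psi_i^\delta$ is the composition of $\pi_1(\intr)\to\Pi$ with $\psi_i$. The union $\mathcal{R}^\circ$ of the sets $\intr$ over $\delta>0$ contains the regular set \cite[Section 2.1]{Pan}. Its preimage in $\hX$ is therefore connected by Theorem \ref{pre:reg}(2), and $\pi_1(\mathcal{R}^\circ)\to\Pi$ is surjective. As $\Pi$ is finitely generated, $\pi_1(\intr)\to\Pi$ is surjective for small $\delta$.
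\end{rem}

\section{Kernel of $\psi_i$}\label{sec:kernel}

We finish the proof of Theorem \ref{thm:A}, and then show that all the kernels it allows occur.

\begin{lem}\label{lem:elliptic}
Let $N$ be a normal subgroup of $\Pi$ such that $\hX/N$ is simply connected. Then $N$ is generated by its elements that have a fixed point in $\hX$.
\end{lem}

\begin{proof}
Let $N_0$ be the subgroup generated by these elements. Then $N/N_0$ acts freely and properly on the connected space $\hX/N_0$, with quotient $\hX/N$. Hence $N/N_0$ is trivial.
\end{proof}

The next lemma is a special case of a result of Wang \cite{Wa}. It follows quickly from Lemma \ref{lem:global}.

\begin{lem}\label{lem:sc}
In the convergence (\ref{CD:cover}), $Y$ is simply connected.
\end{lem}

\begin{proof}
By Theorem \ref{pre:limit}(3) and cocompactness, there is $0<\ell\le1$ such that loops in $Y$ of diameter at most $\ell$ are contractible. Let $c$ be a loop in $Y$, and take loops $c_i$ in $\tM_i$ converging uniformly to $c$. Fix $i$ such that $\eta_i\le\ell/100$ and $f_i\circ c_i$ is $(\ell/100)$-close to $c$.

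Fill $c_i$ by a disk $H$. Triangulate the disk so that the $H$-images of triangles and the $c$-images of boundary edges have diameter at most $\ell/100$. Map the boundary by $c$, the interior vertices by $f_i\circ H$, and the remaining edges to minimal geodesics. By Lemma \ref{lem:global}(3), the boundary of each triangle is sent to a loop of diameter at most $\ell$. So the map extends over the disk.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(2) and (4)]
The map $\phi_i$ sends the class of a loop to the class of a nearby loop in $X$. By (\ref{eq:nearby}), $\phi_i\circ\psi_i$ and $\iota_\star$ agree on a finite generating set of $\Pi$ for large $i$. This proves (2).

As in the proof of Theorem \ref{thm:psi}, it suffices to prove (4) when (\ref{CD:cover}) holds. Then $\hX/\ker\psi_i=Y$ for large $i$. By Lemmas \ref{lem:elliptic} and \ref{lem:sc}, $\ker\psi_i$ is generated by its elements with fixed points. By Lemma \ref{lem:quotient}, $\hX/\ker\iota_\star$ is the universal cover of $X$, so the same is true of $\ker\iota_\star$. Since $\pi_1(X)$ acts freely on this cover, $\ker\iota_\star$ contains every stabilizer.

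The stabilizers are the conjugates of the local groups. An element with a fixed point has finite order, and is conjugate to one that fixes a point of $\overline{B}_D(\hat x)$. Such an element lies in $\Pi(3D)$. The bound on the number of normal generators follows from (\ref{eq:bound}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Write $N_j=\langle\!\langle A_j\rangle\!\rangle$, where $A_j$ is a finite set of nontrivial elements of finite order. Let $A=\bigcup_jA_j$. For $a\in A$, let $k_a$ be its order, let $L_a$ be the link of $W_{k_a}$, and let $m_a$ generate $\pi_1(L_a)$. Let $F$ be the round sphere $S^{n-4}$ if $n\ge5$, and a point if $n=4$.

We first build a compact manifold $P$ with
$$\partial P=\bigsqcup_{a\in A}L_a\times F,\qquad\pi_1(P)=\Pi,$$
in which $m_a$ represents $a$ up to conjugacy. Let $B_a$ be the compact core of the manifold in Example \ref{exmp:ball} with $k=k_a$. Take the interior connected sum of the manifolds $B_a\times F$ and sufficiently many copies of $S^1\times S^{n-1}$. Its fundamental group is the free product of the groups $\Z_{k_a}\times\pi_1(F)$ and a free group. It surjects onto $\Pi$ with $m_a\mapsto a$ and $\pi_1(F)\mapsto e$. The kernel is normally finitely generated, because $\Pi$ is finitely presented. Since the manifold is orientable and $n\ge4$, surgery on finitely many interior circles kills exactly this kernel. The result is $P$.

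Give $P$ a metric that, near $L_a\times F$, is the product of a collar $\{1\le r<1+\tau\}\subseteq W_{k_a}$ with $F$. Let $X$ be obtained by attaching the pieces $\{r\le1\}\times F\subseteq W_{k_a}\times F$. Define $M_{i,j}$ by replacing $\{r\le1/i\}\subseteq W_{k_a}$ with a filling, scaled by $1/i$ and chosen to have $|\Ric|\le1$ after scaling. We use a simply connected filling from Proposition \ref{prop:fill} if $a\in A_j$, and a $\Z_{k_a}$-filling from Example \ref{exmp:ball} otherwise. Then $M_{i,j}\ghto X$, with uniformly bounded Ricci curvature and diameter, and with volume bounded below. After one common rescaling, $|\Ric|\le n-1$.

By van Kampen's theorem, $\pi_1(P)\to\pi_1(M_{i,j})$ is surjective. Its kernel is the normal closure of the elements $a\in A_j$ and $a^{k_a}=e$ for $a\notin A_j$. So the kernel is $N_j$.

The singular set $S$ of $X$ is a disjoint union of copies of $F$. It is thin and contains $\Sigma$, and $X-S$ retracts onto $P$. By Theorem \ref{thm:B}(1), $\pi_1(X-\Sigma)=\pi_1(X-S)=\Pi$. Take the base point in $P$. By (\ref{eq:nearby}), $\psi_i$ is induced by the inclusion $P\subseteq M_{i,j}$ for large $i$, so $\ker\psi_i=N_j$. The local groups along the component indexed by $a$ contain a conjugate of $a\ne e$. Hence $\Sigma=S$, which has dimension $n-4$ if $A$ is nonempty.
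\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Assume (1). After passing to a subsequence, both sequences converge to the same space $X$. By Theorem \ref{thm:A}, $\ker\phi_i=\psi_i(\ker\iota_\star)$ is the normal closure of finitely many elements of finite order. So (2) holds, with common quotient $\pi_1(X)$.

Assume (2). Let $H\le G_1\times G_2$ be the fiber product over the common quotient. Both projections $H\to G_j$ are surjective. Their kernels are the normal closures in $H$ of
$$A_1=\{e\}\times T_2\quad\text{and}\quad A_2=T_1\times\{e\},$$
respectively. Let $E\subseteq H$ be a finite set that contains $A_1\cup A_2$ and projects to generating sets of both $G_1$ and $G_2$. The subgroup $\langle E\rangle$ surjects onto $G_2$, so it contains the kernel of $H\to G_1$. It also surjects onto $G_1$, and hence it equals $H$.

Write $H=\langle E\,|\,R\rangle$, where $R$ is the set of all relations. Then $G_j=\langle E\,|\,R\cup A_j\rangle$. Both groups $G_j$ are finitely presented, so a finite subset $R_0\subseteq R$ suffices in both presentations. Add to $R_0$ a relation $a^{k_a}=e$ of $H$ for each $a\in A_1\cup A_2$. Then $\Pi=\langle E\,|\,R_0\rangle$ is finitely presented, the elements of $A_j$ have finite order in $\Pi$, and $\Pi/\langle\!\langle A_j\rangle\!\rangle\simeq G_j$. Theorem \ref{thm:C} now gives (1).
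\end{proof}

\begin{thebibliography}{FGSW}

\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds, Ann. Probab. 43 (2015).

\bibitem[AMS]{AMS} L. Ambrosio, A. Mondino and G. Savar\'e, Nonlinear diffusion equations and curvature conditions in metric measure spaces, Mem. Amer. Math. Soc. 262 (2019).

\bibitem[An]{An} M. Anderson, Short geodesics and gravitational instantons, J. Differential Geom. 31 (1990).

\bibitem[AS]{AS} G. Antonelli and G. Sz\'ekelyhidi, Removability of non-isolated singularities for Einstein metrics and RCD spaces, arXiv:2609.01464.

\bibitem[BB]{BB} A. Bellati and I. Bustamante, On the topological stability of K\"ahler--Einstein 4-manifolds, arXiv:2610.05795.

\bibitem[Bra]{Bra} L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. 226 (2021).

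\bibitem[Bre]{Bre} C. Brena, Instability of the fundamental group for non-collapsed Ricci-limits, arXiv:2505.17263.

\bibitem[BBP]{BBP} C. Brena, E. Bru\`e and A. Pigati, Lower Ricci curvature bounds and the orientability of spaces, arXiv:2412.19288.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, Metric spaces of non-positive curvature, Springer, 1999.

\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, Boundary regularity and stability for spaces with Ricci bounded below, Invent. Math. 228 (2022).

\bibitem[BPS]{BPS} E. Bru\`e, A. Pigati and D. Semola, Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below, arXiv:2405.03839.

\bibitem[CC1]{CC1} J. Cheeger and T. Colding, On the structure of spaces with Ricci curvature bounded below I, J. Differential Geom. 46 (1997).

\bibitem[CC2]{CC2} J. Cheeger and T. Colding, On the structure of spaces with Ricci curvature bounded below II, J. Differential Geom. 54 (2000).

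\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).

\bibitem[CRX]{CRX} L. Chen, X. Rong and S. Xu, Quantitative volume space form rigidity under lower Ricci curvature bound, arXiv:1604.06986.

\bibitem[CK]{CK} A. Constantin and B. Kolev, The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere, Enseign. Math. 40 (1994).

\bibitem[DG]{DG} G. De Philippis and N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[EKS]{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, Invent. Math. 201 (2015).

\bibitem[FGSW]{FGSW} X. Fu, B. Guo, J. Song and J. Wang, Fundamental groups of Calabi--Yau spaces, arXiv:2610.09269.

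\bibitem[FY]{FY} K. Fukaya and T. Yamaguchi, The fundamental groups of almost nonnegatively curved manifolds, Ann. of Math. 136 (1992).

\bibitem[GH]{GH} G. Gibbons and S. Hawking, Gravitational multi-instantons, Phys. Lett. B 78 (1978).

\bibitem[Gi1]{Gi1} N. Gigli, The splitting theorem in non-smooth context, arXiv:1302.5555.

\bibitem[Gi2]{Gi2} N. Gigli, Nonsmooth differential geometry, Mem. Amer. Math. Soc. 251 (2018).

\bibitem[HS]{HS} S. Honda and S. Sun, From almost smooth spaces to RCD spaces, arXiv:2502.20998.

\bibitem[HH]{HH} H. Huang and X.-T. Huang, Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open 4-manifolds, arXiv:2502.03259.

\bibitem[Ji]{Ji} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited, J. Funct. Anal. 266 (2014).

\bibitem[JLZ]{JLZ} R. Jiang, H. Li and H. Zhang, Heat kernel bounds on metric measure spaces and some applications, Potential Anal. 44 (2016).

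\bibitem[KL]{KL} V. Kapovitch and J. Lott, On noncollapsed almost Ricci-flat 4-manifolds, arXiv:1606.09041.

\bibitem[KM]{KM} V. Kapovitch and A. Mondino, On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces, Geom. Topol. 25 (2021).

\bibitem[Ke]{Ke} C. Ketterer, Cones over metric measure spaces and the maximal diameter theorem, J. Math. Pures Appl. 103 (2015).

\bibitem[LS]{LS} A. Lytchak and S. Stadler, Ricci curvature in dimension 2, J. Eur. Math. Soc. 25 (2023).

\bibitem[MN]{MN} A. Mondino and A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, J. Eur. Math. Soc. 21 (2019).

\bibitem[MW]{MW} A. Mondino and G. Wei, On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space, J. Reine Angew. Math. 753 (2019).

\bibitem[Ot]{Ot} Y. Otsu, On manifolds of positive Ricci curvature with large diameter, Math. Z. 206 (1991).

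\bibitem[Pan]{Pan} J. Pan, Ricci curvature and fundamental groups of effective regular sets, J. Math. Study 58 (2025), 3--21.

\bibitem[PR]{PR} J. Pan and X. Rong, Ricci curvature and isometric actions with scaling nonvanishing property, arXiv:1808.02329.

\bibitem[PW]{PW} J. Pan and G. Wei, Semi-local simple connectedness of non-collapsing Ricci limit spaces, J. Eur. Math. Soc. 24 (2022).

\bibitem[Sa]{Sa} G. Savar\'e, Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem[Su]{Su} I. \c{S}uvaina, ALE Ricci-flat K\"ahler metrics and deformations of quotient surface singularities, Ann. Global Anal. Geom. 41 (2012).

\bibitem[Wa]{Wa} J. Wang, On the limit of simply connected manifolds with discrete isometric cocompact group actions, arXiv:2307.07658.

\bibitem[Wr]{Wr} E. Wright, Quotients of gravitational instantons, Ann. Global Anal. Geom. 41 (2012).

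\bibitem[Zh]{Zh} S. Zhou, A family of 4-manifolds with nonnegative Ricci curvature and prescribed asymptotic cone, arXiv:2406.02279.

\end{thebibliography}

\end{document}
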